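# Uniqueness in law for fractional stochastic Volterra equations with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<H<1/2$. We prove weak existence and uniqueness in law for the scalar equation
$$X_t=x_0+\frac1{\Gamma(H+\frac12)}\int_0^t(t-s)^{H-1/2}\sigma(X_s)\,dB_s$$
for every Borel function $\sigma$ that is bounded and bounded away from zero. No continuity, monotonicity or smallness of oscillation is assumed. The equation is equivalent to an infinite system of Ornstein–Uhlenbeck type.

## 1. Introduction

Fix $0<H<1/2$, and put $\alpha=H+\frac12$ and $K(t)=t^{\alpha-1}/\Gamma(\alpha)$. We study
$$X_t=x_0+\int_0^tK(t-s)\,\big(b(s,X_s)\,ds+\sigma(X_s)\,dB_s\big).\tag{1.1}$$
Since $K(t)=\int_0^\infty e^{-\lambda t}\,\mathfrak m(d\lambda)$ for a positive measure $\mathfrak m$, this is the system
$$dZ_t(\lambda)=-\lambda Z_t(\lambda)\,dt+b(t,X_t)\,dt+\sigma(X_t)\,dB_t,\qquad X_t=x_0+\int Z_t\,d\mathfrak m,\qquad Z_0=0.$$
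Our main result, Theorem 7.4, is that (1.1) is weakly well posed whenever $b$ and $\sigma$ are bounded Borel functions and $\inf|\sigma|>0$.

For $H=1/2$ this is a classical case of the Engelbert–Schmidt theorem [ES], proved by writing $X$ as a time change of Brownian motion. For $H<1/2$ the solution is neither Markov nor a semimartingale. Ellipticity alone is no reason to expect uniqueness, which already fails for measurable coefficients in three dimensions [N].

Athreya, Bass, Gordina and Perkins [ABGP] asked how little regularity a nondegenerate equation of Ornstein–Uhlenbeck type needs. They proved uniqueness under Hölder and summability conditions. These exclude coefficients that depend on an unbounded functional of the state, such as $X_t$ above or a point value of the stochastic heat equation. For the heat equation, Han [Hn] has since proved uniqueness in law for every positive Hölder exponent, and [PN] treats continuous nondecreasing coefficients vanishing at zero.

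The closest work on (1.1) is that of Hamaguchi [Ha]. He proves weak well-posedness, in any dimension, for nondegenerate $\sigma$ with Hölder exponent greater than $1/(2\alpha)$. He also raises the question of weakening or removing this condition. The same threshold appears in the pathwise uniqueness theorem of Mytnik and Salisbury [MS]. Weak existence for continuous coefficients is in [ACLP]. In one dimension we remove regularity altogether.

Our proof studies, for smooth $\sigma$, the sensitivity $\gamma_t$ of an expectation to the size of the noise at time $t$. We show that $\gamma$ is uniformly integrable, with bounds independent of the smoothness of $\sigma$. There are three ingredients.

1. *Convexity.* The equation preserves directional convexity. This gives $\gamma\ge0$ and a Harnack inequality for second differences of the value function. For interacting diffusions the preservation is due to Cox, Fleischmann and Greven [CFG]. Our splitting scheme is in the spirit of [A] and [CF], and the use of forward curves follows [VZ].
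2. *Time changes.* A smooth time change multiplies $\sigma$ by a function of time, up to a Girsanov transformation. This controls local averages of $\gamma$.
3. *A Carleson estimate.* The deviations of $X$ from a Gaussian process are square summable over dyadic scales. The passage from a Carleson condition and doubling to absolute continuity is modelled on the theory of elliptic measure [FKP].

Section 2 sets up notation, and Section 3 contains the estimates for the value function. Existence is proved in Section 4. Sections 5 and 6 treat the Carleson estimate and time changes, and Section 7 proves uniqueness.

The constants $c,C,N$ may change from line to line. They depend only on $H$ and on the data $\Lambda,T,\Psi,\mu,\delta$ introduced below, and **never on derivatives of $\sigma$**. We write $E_t$ for conditional expectation at time $t$, and set $\theta=H/10$.

## 2. Preliminaries

Until Theorem 7.4 we take $b=0$ and $\sigma>0$. Put $a=\sigma^2$ and assume $\Lambda^{-1}\le a\le\Lambda$. Call $\sigma$ *regular* if it is also smooth with bounded derivatives. Call a continuous martingale *admissible* if $\Lambda^{-1}\le d\langle M\rangle/dt\le\Lambda$.

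**Curves and inputs.** A *curve* at time $s$ is a locally bounded Borel function $g$ on $(s,\infty)$. For regular $\sigma$, $E^{s,g}$ refers to the solution of
$$X_t=g(t)+\int_s^tK(t-u)\,dM_u,\qquad dM=\sigma(X)\,dB.$$
The curves $g_t(r)=g(r)+\int_s^tK(r-u)\,dM_u$, $r>t$, form a Markov process.

For $\eta$ on $(s,\infty)$ let $I\eta=K*\eta$. We call $\eta$ the *input* of $h=I\eta$. Extending $h$ by zero,
$$I^{-1}h(r)=\int_{-\infty}^r(h(r)-h(u))\,\nu(r-u)\,du,\qquad \nu(x)=\frac{\alpha x^{-1-\alpha}}{\Gamma(1-\alpha)}.$$
For $u<t$, the input of $K(\cdot-u)$ restricted to $(t,\infty)$ is the probability density
$$o_u(r)=\frac{\sin\pi\alpha}{\pi}\,\frac{(t-u)^\alpha}{(r-t)^\alpha(r-u)},\qquad r>t.$$
Put $\Pi_t\eta=\eta1_{(t,\infty)}+\int_s^to_u\,\eta(u)\,du$. If $h=I\eta+K*dW$ for a martingale $W$ stopped at $t$, then the input of $h$ restricted to $(t,\infty)$ is
$$\Pi_t\eta+\int_s^to_u\,dW_u=\eta+\int_s^th(u)\,\nu(\cdot-u)\,du.\tag{2.1}$$

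Set $\omega_{t,\ell}=\sqrt\ell\,o_{t-\ell}$ and $\|\eta\|_{t,\ell}=\sup|\eta|/\omega_{t,\ell}$. We have $\Pi_t\omega_{s,\ell}\asymp\omega_{t,\ell}$ for $t-s\le C\ell$, and
$$(L/\ell)^H\le\omega_{t,L}/\omega_{t,\ell}\le(L/\ell)^{1+H},\qquad L\ge\ell.$$
Write $\omega=\omega_{t,1}$. Then $o_u\asymp\omega$ when $t-u\asymp1$, and
$$o_u+(t-u)|\partial_uo_u|\le C(t-u)^{\alpha-1}\omega,\qquad t-u\le C.\tag{2.2}$$

**Moduli.** Let $\varpi_\ell(x)=\sqrt x\,\max\big(1+\log(\ell/x),(x/\ell)^{1/6}\big)$. The *modulus* of $M$ on an interval, at scale $\ell$, is $1+\sup|M_t-M_u|/\varpi_\ell(t-u)$. On an interval of length $C\ell$ it has Gaussian tails conditionally on the past. The letter $\xi$ denotes any variable $\ge1$ with such tails. Integration by parts and (2.2) give $\|\int_s^to_u\,dM_u\|_{t,\ell}\le C\xi$ for $t-s\le C\ell$.

For a solution started from a constant curve, put
$$m(t,\ell)=1+\sup_{u<t}\frac{|M_t-M_u|}{\varpi_\ell(t-u)},\qquad \Xi(s,\ell)=\sup_{s\le t\le s+100\ell}m(t,\ell).$$
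Then
$$m(t,\ell')\le\big(1+\log(\ell/\ell')\big)\,m(t,\ell)\quad(\ell'\le\ell),\qquad E_t\,\Xi(s,\ell)^N\le C\,\Xi(s,\ell)^N\quad(t\ge s).\tag{2.3}$$
Another integration by parts gives
$$|g_t^{(k)}(t+x)|\le C_k\,m(t,\ell)\,x^{\alpha-1-k}\varpi_\ell(x),\qquad k\ge1.\tag{2.4}$$

**The value function.** Fix $T>0$, a smooth $\mu\ge0$ supported in $(T+1,T+2)$, and a smooth increasing convex $\Psi$ with bounded derivatives. For regular $\sigma$ let
$$F=\Psi\Big(\int\mu\,g_T\Big),\qquad f(s,g)=E^{s,g}F.$$
The linearized equation shows that $f(s,\cdot)$ has continuous directional derivatives $Df(s,g)h$ for $h\in L^2_{\rm loc}$. We write $Df[\eta]=Df\,I\eta$. By Girsanov's theorem, $f$ is smooth along square integrable inputs.

Replacing $X$ by $\ell^{-H}X_{s+\ell\,\cdot}$ and $f$ by $f/\ell$ preserves $\Lambda$. This is what we mean by taking $s=0$ and $\ell=1$.

**Lemma 2.1.** *Let $\sigma$ be regular and $\eta\ge0$.*

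*(a) Let $X,X'$ start from $g$ and $g+I\eta$. Let them be driven by $B$ and by $\int\cos\phi(X'-X)\,dB+\int\sin\phi(X'-X)\,dB'$, where $B'$ is independent of $B$, $\phi$ is Lipschitz and $\phi(0)=0$. Then $X'\ge X$. Hence, by (2.1), $g_t'-g_t$ has a nonnegative input.*

*(b) $Df(s,g)[\zeta]=\int p(s,g)\,\zeta$, where $0\le p\le C$ and $p(s,g+I\eta)\ge p(s,g)$.*

*(c) There is a predictable $\gamma\ge0$ with the following property. If $\sigma(X_t)$ is replaced by $(1+\varepsilon v_t)\sigma(X_t)$ with $v$ bounded and predictable, then $\partial_\varepsilon EF|_{\varepsilon=0}=E\int_0^Tv\gamma$.*

**Proof.** For a step $h$ let $K_n=h^{\alpha-1}\binom{n+\alpha-1}{n}$. Replace $K(t-u)$ by $K_{\lfloor t/h\rfloor-\lfloor u/h\rfloor}$, and $g$ by its averages $g_n$ over the steps. These kernels are at most $CK$ and converge a.e. So the solutions converge in $L^2$, by Gronwall's lemma.

We have $K_n=\sum_{i=1}^n\pi_iK_{n-i}$, where the $\pi_i\ge0$ are the coefficients of $1-(1-x)^\alpha$. The approximating equation is therefore the following dynamics on masses $y_n$, initially $y_n=\int_{nh}^{(n+1)h}\eta$. During step $n$ only $y_n$ moves, by $dy_n=\sigma(g_n+K_0y_n)\,dB$. At the end of the step, $\pi_iy_n$ is added to $y_{n+i}$. The argument of $\Psi$ is an increasing affine function of the masses.

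In (a), the difference of the two running masses solves a linear equation, so it stays nonnegative.

For (b), consider increasing functions of the masses whose second differences, pure and mixed, are nonnegative. Redistribution preserves this class. So does a diffusion step, because a one-dimensional martingale diffusion preserves monotonicity and convexity [Ho]. This passes to the limit. The bound $p\le C$ follows from (a) with $\phi=0$, since $E(g_T'-g_T)=I\eta$.

In (c), the derivative is a bounded linear functional of $v\in L^2$, which defines $\gamma$. For positivity it is enough to take $v=1_A1_{(s,t]}$ with $A\in\mathcal F_s$. On $A$ this runs some diffusion steps for a longer time. By convexity, that increases the value. ∎

Let $\psi$ be an adapted input that is $\mathcal F_t$-measurable on $(t,\infty)$. Its first order effect on $EF$ is
$$\mathcal D(\psi)=E\Big[f(t,g_t)\int_s^t\frac{\psi\,dM}{a(X)}+Df(t,g_t)[\psi1_{(t,\infty)}]\Big].$$
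By Girsanov's theorem this does not depend on the choice of such $t$. By (b), $|\mathcal D(\psi)|\le CE\|\psi\|_1$.

## 3. Estimates

In this section $\sigma$ is regular. The first lemma passes from bounded inputs to integrable ones.

**Lemma 3.1.** *Suppose $U(t,g')=E^{t,g'}U(t',g_{t'})$ for $0\le t\le t'\le1$. Fix $g$. Suppose that for all $R\ge1$ and $g'=g+I\eta'$ with $\|\eta'\|_{t,1}\le R$,*
$$|DU(t,g')[\psi]|\le AR^N\quad\text{whenever }|\psi(r)|\le(1+r)^{-1-\alpha}.$$
*Suppose also that $|DU(t,g')[\eta]|\le A'R^N\|\eta\|_1$ for some finite $A'$. Then $|DU(0,g)[\eta]|\le C_NA\|\eta\|_1$ for $\eta$ supported in $[0,\frac12]$.*

**Proof.** Let $t_k=1-4^{-k}$. Let $A_k\le A'$ be the best constant in the second hypothesis at time $t_k$, for inputs supported in $[t_k,t_k+4^{-k}/2]$. Take a small such $\eta\ge0$. Couple solutions from $g'$ and $g'+I\eta$ as in Lemma 2.1(a), with
$$\sin^2\phi(w)=\min(1,\|\sigma'\|_\infty w^+).$$
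This coupling exists as a weak limit of Lipschitz ones, so it is ordered.

Let $\zeta\ge0$ be the input of the difference at time $t_{k+1}$. Its mass is the terminal value of the nonnegative martingale $W=\|\eta\|_1+M'-M$. The choice of $\phi$ gives $|d\langle W,M\rangle|\le C\,d\langle W\rangle$.

Weight the law by $W/\|\eta\|_1$. Then $W$ is a three-dimensional Bessel process run with a Lipschitz clock, so its drift $\int d\langle W\rangle/W$ has subgaussian increments. The drift of $M$ is dominated by a constant times this one. Hence the moduli $\xi$ of $M$ and $M'$ satisfy $E[W\xi^{2N}]\le C_N\|\eta\|_1$.

Split $\zeta=\zeta^0+\zeta^1$ at $t_{k+1}+\varepsilon4^{-k}$, where $\varepsilon\le\frac18$. Since $E\zeta=\Pi\eta$, we have $E\|\zeta^0\|_1\le C\varepsilon^{1-\alpha}\|\eta\|_1$. Also $\|\zeta^0\|_1\le W$. By (2.1), $\int(X'-X)\le CW$, and so $\zeta^1\le C\varepsilon^{-2}16^kW(1+r)^{-1-\alpha}$. The Cauchy–Schwarz inequality now gives
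$$A_k\le C_N\varepsilon^{(1-\alpha)/2}A_{k+1}+C_N\varepsilon^{-2}16^kA.$$
Choose $\varepsilon$ so that the first coefficient is at most $1/32$, and iterate. ∎

For a curve $g$ define
$$P_R^{t,\ell}=p(t,g+RI\omega_{t,\ell})-p(t,g-RI\omega_{t,\ell})\ge0,\qquad O_R^{t,\ell}=\ell^{-1}\int P_R^{t,\ell}\,\omega_{t,\ell},$$
$$G(t,g,\ell)=1+O_1^{t,\ell},\qquad G^*(t,g,\ell)=\sup_{L\ge\ell}(\ell/L)^\theta G(t,g,L).$$
Thus $G$ measures the curvature of $f$ at scale $\ell$, and $\ell G$ increases with $\ell$. Put $\rho(\eta)=f(t,g+I\eta)-f(t,g)-Df(t,g)[\eta]$. By Lemma 2.1(b),
$$|\rho(\eta)-\rho(\eta')|\le\int P_R^{t,\ell}\,|\eta-\eta'|\qquad\text{if }\|\eta\|_{t,\ell},\|\eta'\|_{t,\ell}\le R.\tag{3.1}$$

Fix $\delta>0$. Starting times are at most $T-\delta$, and an earlier estimate may be quoted with $\delta/2$ in place of $\delta$. Let $\ell_*$ be a small multiple of $\delta$. At scales $\ell>\ell_*$ we use the trivial bound $O_R^{t,\ell}\le C/\sqrt\ell\le C$. At smaller scales all time windows end before $T$.

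**Proposition 3.2.** *Let $s\le t\le s+100\ell$, $R\ge1$, $\|\eta\|_{t,\ell}\le R$ and $\ell/2\le\ell'\le2\ell$. Then*
$$O_R^{t,\ell}\le CR^NG(s,g,\ell),\qquad cR^{-N}\le\frac{G(t,g+I\eta,\ell')}{G(s,g,\ell)}\le CR^N.\tag{3.2}$$
*The second estimate also holds for $G^*$. Moreover,*
$$|Df(t,g)[\zeta]|\le C\ell\,G(t,g,\ell)\,\|\zeta\|_{t,\ell}\quad\text{if }I\zeta=0\text{ after }t+10\ell.\tag{3.3}$$

**Proof.** *A backward bound.* Let $t\le t'\le t+C\ell$ and $0\le\zeta\le\omega_{t,\ell}$. Apply the Markov property at $t'$, subtract the affine part, and use (3.1). Since $f$ is convex along $\zeta$, its slopes are controlled by its values. We obtain
$$\big|Df(t,g+I\eta)[\zeta]-Df(t',g)[\Pi_{t'}\zeta]\big|\le C\ell\,E\big[(R+\xi)\,O^{t',\ell}_{C(R+\xi)}\big].\tag{3.4}$$
In particular, $\ell O_R^{t,\ell}$ obeys the same bound.

*A forward bound.* We claim that
$$P_1^{t,\ell}\ge c_R\,P_R^{t+\ell,2\ell}\quad\text{on }(t+\ell,\infty).\tag{3.5}$$
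Take $t=0$ and $\ell=1$. Run $X^\pm$ from $g\pm I\omega$, with independent noises until they meet and the same noise afterwards. By (2.1) and Lemma 2.1(a), the inputs stay ordered.

For independent copies, Girsanov's theorem shows that with probability at least $c(A)$ both $M_r^\pm\mp Ar$ have modulus at most $C$. On that event $X^+_r-X^-_r\ge c-Cr^{H/2}+cAr^\alpha$. If $A$ is large, the copies therefore do not meet, and their inputs at time 1 lie above $R\omega_{1,2}$ and below $-R\omega_{1,2}$. Now apply the Markov property to the increasing function $Df[\phi]$, where $\phi\ge0$ is supported after time 1. This proves (3.5).

*Absorption.* Let $L_k=2^k\ell$, $t_k=s+L_k-\ell$ and $O_k(R)=O_R^{t_k,L_k}$. Iterating (3.5) shows that the part of $O_k(R)$ coming from $r>t_k+\varepsilon L_k$ is at most $C_{R,\varepsilon}C_0^kG(s,g,\ell)$. Here $C_0$ does not depend on $R$ or $\varepsilon$. Put
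$$\Sigma=1+\sup\{C_0^{-k}R^{-N}O_k(R):\ k\ge1,\ L_k\le\ell_*,\ R\ge1\}<\infty.$$

Choose $n$ minimal with $2^{nH}\ge R$. Then $O_k(R)\le2^nO_1^{t_k,L_{k+n}}\le C_N2^nC_0^{k+n}\Sigma$ by (3.4). So for suitable $N$ and $R_0$, the terms with $R>R_0$ are at most $\Sigma/2$.

For $R\le R_0$ it remains to treat $\omega^\varepsilon=\omega_{t_k,L_k}1_{\{r\le t_k+\varepsilon L_k\}}$. By convexity, bound the derivatives along $\omega^\varepsilon$ by increments of $f$. Couple the two solutions in each increment synchronously up to $t_{k+1}$. Their input difference $\zeta$ satisfies
$$0\le\zeta\le C\xi\,\omega_{t_{k+1},L_{k+1}},\qquad E\zeta\le C\varepsilon^{1-\alpha}\omega_{t_{k+1},L_{k+1}}.$$
The affine parts of the two increments cancel. By (3.1), this part of $O_k(R)$ is at most
$$C_{R_0,N}\,C_0^k\,\Sigma\sum_nn^N\min(\varepsilon^{1-\alpha},ne^{-cn^2}).$$
For small $\varepsilon$ we get $\Sigma\le\Sigma/2+CG(s,g,\ell)$.

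Now (3.4) with $t'=t_7$ gives the first estimate, and hence the upper bound in the second. It also gives $G(s,g,\ell)\le CG(t,g,\ell)$. Exchanging $g$ and $g+I\eta$ yields the lower bound. The statement for $G^*$ follows because $\|\eta\|_{t,L}$ decreases in $L$. Finally, (3.3) is (3.4) applied to $\zeta^\pm$. ∎

**Corollary 3.3.** *Take $\ell=1$ and $t=0$, and let $J_L=[L,2L]$ for $L\in2^{\mathbb Z}$. If $|\zeta(r)|\le(1+r)^{-4/3}$, then*
$$|D^2f(0,g)[\eta,\zeta]|\le CG^*(0,g,1)\sum_L\max\big(1+\log\tfrac1L,\,L^\theta\big)\sqrt L\,\|\eta\|_{L^2(J_L)}.\tag{3.6}$$
*There is also $c_1>0$ such that $G^*(0,g+c_1I\zeta,1)\le CG^*(0,g,1)$.*

The sum is finite for $\eta=\omega$ and for $\eta=\zeta$. If $\eta$ is singular at $0$, we read (3.6) as a Lipschitz bound for $Df[\zeta]$, obtained by truncation.

**Proof.** For inputs supported in $[0,4L]$, Girsanov's formula, (3.1) and (3.2) give
$$|D^2f[\eta,\phi]|\le C\|\eta\|_2\|\phi\|_2\,L\,G(L).\tag{3.7}$$
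This holds also for $L>\ell_*$, because inputs after $T$ only shift the argument of $\Psi$.

Let $\phi$ be supported in $J_L$. Apply Lemma 3.1 at scale $L\wedge\ell_*$ to $U=Df[\phi]$. Its first hypothesis follows by summing (3.7) over larger scales, since $\sum_n2^{-nH}G(2^nL)\le CG^*(L)$. Its second holds for bounded $\phi$ because $\sigma$ is regular, and such $\phi$ are dense. Together with (3.7) for comparable scales, this gives, for $\eta$ supported in $J_{L'}$,
$$|D^2f[\eta,\phi]|\le C\sqrt{LL'}\,\|\eta\|_2\|\phi\|_2\,G^*(L\vee L').\tag{3.8}$$
Summing, with $G^*(L)\le G^*(1)\max(L^{-1},L^\theta)$, proves (3.6).

Let $\bar G<\infty$ be the supremum of $G^*(0,g+c_1I\zeta,1)$ over all such $\zeta$. For $L\ge1$ we have $\|\zeta1_{[0,L]}\|_{0,L}\le C$, so (3.2) handles this part of $\zeta$. By (3.8), the remaining part changes $G(L)$ by at most $Cc_1\bar G$. Hence $\bar G\le CG^*(0,g,1)+Cc_1\bar G$, and we take $c_1$ small. ∎

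We next compare with Gaussian dynamics. Take $s=0$, $\ell=1$ and $t\in[1,10]$, and write $G_t=G(t,g,1)$. For deterministic $v:[0,t]\to[c,C]$ put
$$\tilde f_v(\eta)=Ef\Big(t,\ g+I\Big(\eta+\int_0^to_u\sqrt{v(u)}\,dB_u\Big)\Big).$$

**Lemma 3.4.** *(a) If $\zeta\asymp\omega$ and $|x|\le1$, then $\tilde f_v(x\zeta)+\tilde f_v(-x\zeta)-2\tilde f_v(0)\ge cx^2(G_t-1)$.*

*(b) If $v\le v'$, then $\tilde f_{v'}(0)-\tilde f_v(0)\ge c(G_t-1)\int_0^{t-1/2}(v'-v)$. If also $v=v'$ on $[t-\frac12,t]$, the left side is at most $CG_t\int(v'-v)$.*

**Proof.** Let $\zeta_0=\int o_uv(u)\,du\asymp\omega$. The Gaussian input equals $\eta^\perp+Z\zeta_0$, where $Z$ is an independent normal variable with variance $\asymp1$ and density $\varphi$. The second derivative of $\tilde f_v$ at $\eta$ along $\zeta_0$ is therefore
$$E\int\varphi(x)\,d_x\,Df\big(t,g+I(\eta+\eta^\perp+x\zeta_0)\big)[\zeta_0].$$
The integrator is increasing. Restricting to a large bounded interval shows that this is at least $c(G_t-1)$ when $\|\eta\|\le C$. By (3.2) it is always at most $C(1+\|\eta\|)^NG_t$. Monotonicity of $p$ transfers both bounds to every direction $\zeta\asymp\zeta_0$. This gives (a).

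For (b), add the extra variance as small independent Gaussian increments in the directions $o_u$. Each has a nonnegative effect, and $o_u\asymp\omega$ for $u\le t-\frac12$. ∎

**Lemma 3.5.** *Let $M$ be admissible, with rate $a_u$, and let $\bar a\in[\Lambda^{-1},\Lambda]$. Suppose*
$$\Big\|\int_u^t(a_r-\bar a)\,dr\Big\|_{L^2}\le\beta\,(t-u)^{1-\theta},\qquad0\le u\le t.\tag{3.9}$$
*Then there are an adapted time change $\tilde u$ of $[0,t]$ and a Brownian motion $\tilde M$ of variance $\bar a$ with $d\tilde M_{\tilde u}=\lambda_u\,dM_u$. They satisfy $\lambda\asymp1$, $t-\tilde u\asymp t-u$ and*
$$\|\lambda_u-1\|_{L^2}+\frac{\|\tilde u-u\|_{L^2}}{t-u}\le C\beta(t-u)^{-\theta}.$$
*For a deterministic Lipschitz function $j$, let $\eta=\int o_uj(u)\,dM_u$ and $\tilde\eta=\int o_uj(u)\,d\tilde M_u$. Then*
$$\|\eta(r)-\tilde\eta(r)\|_{L^2}\le C\beta\,\omega(r),\qquad E\big[\xi^N|\rho(\eta)-\rho(\tilde\eta)|\big]\le C\beta G_t.\tag{3.10}$$

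**Proof.** Let $\kappa=2\Lambda^2$, and solve
$$\tilde u'=\lambda^2a/\bar a,\qquad\lambda^2=1+x,\qquad x=\kappa\,\frac{u-\tilde u}{t-u},\qquad\tilde u(0)=0.$$
Then
$$(t-u)\,x'=-(\kappa a/\bar a-1)\,x-\kappa\,(a/\bar a-1).$$
Since $1\le\kappa a/\bar a-1\le C$, the quantity $1+x$ stays in $[c,C]$. Lévy's theorem shows that $\tilde M$ is a Brownian motion.

Put $A_u=\int_u^t(a-\bar a)$. Variation of constants and integration by parts give
$$|x_u|\le C\Big(\frac{|A_u|}{t-u}+(t-u)|A_0|+(t-u)\int_0^u\frac{|A_r|}{(t-r)^3}\,dr\Big).$$
So $\|x_u\|_{L^2}\le C\beta(t-u)^{-\theta}$. The Itô isometry, (2.2) and $\theta<H$ give the first part of (3.10). For the second, split according to the size of $\xi+\|\eta\|+\|\tilde\eta\|$, and use (3.1), (3.2) and Cauchy–Schwarz. ∎

Let $\beta(s,g,\ell)$ be the infimum of the $\beta$ for which the rescaled solution from $(s,g)$ satisfies (3.9), for some $\bar a$ and some $t\in[9,10]$. For $\ell>\ell_*$ put $\beta=1$. Below, $\bar a$ and $t$ are nearly optimal, and $\tilde g=g+I\int o_u\,d\tilde M_u$. The quantities $\beta,G,G^*$ are taken at $(0,g,1)$.

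**Corollary 3.6.** *(a) If $\psi$ is as in the definition of $\mathcal D$ and $|\psi(r)|\le\xi(1+r)^{-1-\alpha}$, then*
$$\big|\mathcal D(\psi)-E\,Df(t,\tilde g)[\Pi_t\psi]\big|\le C\beta G^*.$$
*In particular,*
$$|Df(0,g)h|\le C\beta G^*\|h\|_{C^1}\quad\text{for }h\text{ supported in }[\tfrac12,8].\tag{3.11}$$

*(b) There is $c_2>0$ such that, for every $n$, $G(0,g,2^{-n})\ge c_2G$ provided $\beta\le\beta_0(n)$.*

**Proof.** (a) For the affine part of $f(t,\cdot)$ the two terms agree. Let $S=\int_0^t\psi\,a^{-1}dM$. By (3.10) and the Clark–Ocone formula for $\tilde M$,
$$E[\rho(\eta)S]=E[\rho(\tilde\eta)S]+O(\beta G)=E\int_0^tD\rho(\tilde\eta)[\lambda_uo_{\tilde u}]\,\psi_u\,du+O(\beta G).$$
By (2.2), replacing $\lambda_uo_{\tilde u}$ by $o_u$ costs $O(\beta G)$. In the term with $\psi1_{(t,\infty)}$, replacing $g_t$ by $\tilde g$ costs $O(\beta G^*)$, by (3.6) and (3.10). For (3.11) take $\psi=I^{-1}h$, so that $\Pi_t\psi=0$.

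(b) Let $\phi=c\,2^{n/2}1_{[0,2^{-n}]}\le\omega_{0,2^{-n}}$. Then $\|\phi\|_2=c$ and $\Pi_t\phi\asymp2^{-n/2}\omega$. By Girsanov's theorem, the solutions from $g\pm I\phi$ satisfy (3.9) with $C\sqrt\beta$. Lemmas 3.5 and 3.4(a) give
$$2^{-n}O_1^{0,2^{-n}}\ge f(0,g+I\phi)+f(0,g-I\phi)-2f(0,g)\ge c\,2^{-n}(G_t-1)-C\sqrt\beta\,G.$$
Since $G_t\asymp G$, the claim follows. ∎

## 4. Existence

We need an estimate of Krylov type. Let $k_y(z)=y/(\pi(y^2+z^2))$.

**Lemma 4.1.** *Let $g$ be a curve, $M$ any admissible martingale, and $X_t=g(t)+\int_0^tK(t-u)\,dM_u$. Let $\tau$ be independent and uniform on a subinterval of $[\frac14,1000]$ of length at least $\frac14$. Then $X_\tau$ has a density $p$ with*
$$\int p\log\frac p{p*k_1}\le C.$$
*Consequently, for Borel $A$,*
$$P(X_\tau\in A)\le\frac C{\log(1/\sup1_A*k_1)}.\tag{4.1}$$

**Proof.** Relative entropy is lower semicontinuous, so we may assume that the rate $a_u$ is a simple process. It can then be realized in a Brownian filtration enlarged at time zero.

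Let $u(y,z)=Ek_y(X_\tau-z)$ and $h(y)=\int u\log u\,dz$. Then $h''=\int|\nabla u|^2/u\,dz$. For $1\le y\le2$, $h(y)$ is within $C$ of $E\log u(1,X_\tau)$. So it suffices to show that $\int_0^2yh''\,dy\le C$.

Fix $\tau=t$. Let $Z_s=g_s(t)$ and
$$V_s=E_s\int_s^tK(t-r)^2a_r\,dr\asymp(t-s)^{2H}.$$
Then $\bar V=V+\langle Z\rangle$ is a martingale. Let $\varphi=y\nabla k_y(\cdot-z)$, and let $\psi(v,\cdot)$ be its convolution with the centred normal law of variance $v$. Itô's formula gives
$$E\varphi(X_t)=E\psi(V_0,Z_0)+E\int_0^t\Big(\psi_{vx}\,d\langle\bar V,Z\rangle+\tfrac12\psi_{vv}\,d\langle\bar V\rangle\Big).$$
Put the derivatives on the wider of the two kernels. With $r=\sqrt v$, this gives
$$r^3|\psi_{vx}|+r^4|\psi_{vv}|\le C\min(r/y,y/r)\,k_{r+y}(x-z).$$
It also gives $|\psi|\le Cy\,k_1(x-z)$ when $v\asymp1$.

Divide $[0,t]$ into the blocks $t-s\in[2^{-i-1}t,2^{-i}t]$. Let $r_i=2^{-iH}$, and let $Z^i$ be the value of $Z$ at the start of block $i$. Let $Q_i$ be the conditional expectation, at that time, of the increment of $r_i^{-4}\langle\bar V\rangle$ over the block. On the block $\bar V$ oscillates by at most $Cr_i^2$. So the conditional second moment of that increment is at most $CQ_i$. Hence
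$$y|\nabla u|\le Cy\,u(1,z)+C\sum_i\min(r_i/y,y/r_i)\,E\big[Q_i^{1/2}k_{r_i+y}(Z^i-z)\big].$$
Also $Ek_{r_i+y}(Z^i-z)\le Cu(r_i+y,z)\le C(1+r_i/y)\,u(y,z)$. By Cauchy–Schwarz,
$$y^2h''(y)\le Cy+C\Big(\sum_i\min(r_i/y,y/r_i)^{1/2}(EQ_i)^{1/2}\Big)^2.$$

It remains to bound $\sum_iEQ_i$. Write $E_sa_r=E_0a_r+\int_0^s\mathfrak a_u(r)\,dB_u$. Minkowski's inequality gives the Hardy inequality
$$\int_s^{1000}\Big|\int_s^t(t-r)^{2H-1}\mathfrak a_s(r)\,dr\Big|^2\frac{dt}{(t-s)^{4H}}\le C\int_s^{1000}\mathfrak a_s(r)^2\,dr.$$
Integrate in $s$ and take expectations. The left side dominates $c\sum_iEQ_i$, and the right side is bounded because $a$ is.

The estimate (4.1) follows from the entropy inequality. ∎

**Theorem 4.2.** *Let $a_n\to a$ locally in measure, all with values in $[\Lambda^{-1},\Lambda]$. Then any solutions $X^n$ for $a_n$ are tight, and every limit is a solution for $a$. In particular, a weak solution exists for every Borel $a$ with these bounds.*

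**Proof.** Kolmogorov's criterion gives tightness of $(X^n,M^n,\langle M^n\rangle)$. In any limit, $M$ is admissible and $X=x_0+K*dM$.

Choose a continuous bounded $a'$ close to $a$ in measure on a large interval. Apply (4.1) on dyadic time intervals. It shows that $E\int_0^T|a_n-a'|(X^n)$ is small for large $n$, and that $E\int_0^T|a-a'|(X)$ is small. Hence $\langle M\rangle=\int a(X)$.

For existence, take the $a_n$ to be mollifications of $a$. ∎

## 5. A Carleson estimate

Let $\sigma$ be regular, and consider the solution from $x_0$. Condition at some time, and rescale that time to $0$ and some scale $\ell\le\ell_*$ to $1$.

**Proposition 5.1.** *Suppose $m(0,1)\le A$. There are random variables $\mathbf B(s,2^{-i})\ge0$ with*
$$\beta(t,g_t,2^{-i})^2\le E_t\,\mathbf B(s,2^{-i})\qquad\text{for }s\le t\le s+30\cdot2^{-i},$$
*such that, for every $N$,*
$$\sum_{i\ge0}\int_{1/2}^2E\big[\Xi(s,2^{-i})^N\,\mathbf B(s,2^{-i})\big]\,ds\le C(A,N).$$

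The difficulty is the weight $\Xi^N$. To handle it, we bound $\beta$ by functions of the level $X_t$ alone.

Let $U_1,U_2,\dots$ be independent and uniform on $[1,2]$. Let $\chi$ be the density of $\sum_i2^{-i}U_i$; it is smooth and supported in $[1,2]$. For a curve $g$ at time $s$, let $Y(g,\ell)$ and $S(g,\ell)$ be the mean and standard deviation of $\int\chi(r)\,a(X_{s+\ell r})\,dr$. Let $|g|_\ell$ be the supremum of $|I^{-1}g|/\omega_{s,\ell}$ on $(s,s+2\ell]$. By (2.4), $|g_t-X_t|_\ell\le Cm(t,\ell)$.

**Proof.** Put $Y_j(t)=Y(g_t,2^{-j})$ and
$$\Delta_j(t)=\int_1^2Y_{j+1}(t+2^{-j-1}x)\,dx-Y_j(t).$$
This is $\mathcal F_{t+2^{-j}}$-measurable and $E_t\Delta_j(t)=0$. Hence, for deterministic $\phi$,
$$E\Big(\int\phi\,\Delta_j\Big)^2\le C2^{-j}\int\phi^2\,E\Delta_j^2.\tag{5.1}$$
Let $\chi_j\le2\cdot1_{[1/2,2]}$ be the density of $\sum_{i\le j}2^{-i}U_i$. Then
$$\int\chi\,a(X)=\int\chi_1Y_1+\sum_{j\ge1}\int\chi_j\Delta_j.\tag{5.2}$$
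Telescoping $\int EY_j^2$ gives $\sum_j\int_0^5E\Delta_j^2\le C$. With (5.1) and (5.2), this yields
$$\sum_j\int_1^2E\,S(g_t,2^{-j})^2\,dt\le C.\tag{5.3}$$

Let $r_j=2^{-jH}$, and let $N_0$ be a large constant. Define
$$q_j(z)=\sup_g\frac{|Y(g,2^{-j})-Y(z,2^{-j})|}{(1+|g-z|_{2^{-j}})^{N_0}},\qquad q_j^*(z)^2=\sum_{k\ge0}\sum_{n\in\mathbb Z}\frac{2^{-3k/4}\,q_{j+k}(z+nr_{j+k})^2}{(1+|n|r_k)^4}.$$
Then $q_j(z')\le C(1+|z-z'|/r_j)^{N_0}q_j(z)$. Since $E\Delta_j=0$, also $|Y(z,2^{-j})-Y(z,2^{-j-1})|\le Cq_{j+1}(z)$.

*Step 1. Given $\varepsilon>0$, for all large $R$ and every $g$ with $|g-z|_{2^{-j}}\le R$,*
$$q_j(z)\le C_{R,\varepsilon}\,S(g,2^{-j})+\varepsilon\,q_j^*(z).\tag{5.4}$$

Take $j=0$. Start at a time in $[0,\frac14]$ from a curve $g'$ with $|g'-z|_1\le R'$, where $R'\ge1$. Away from its starting time, $g'$ is $\alpha$-Hölder with constant $CR'$ and its input is bounded by $CR'$. So for $u$ in the support of $\chi_k$,
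$$|X_u-z|\le C(R'+\xi),\qquad|g_u-X_u|_{2^{-k}}\le C\big(R'2^{-k/4}+(1+k)\xi\big).\tag{5.5}$$

Choose $k$ with $2^{k/4}\asymp R'$ and write $Y(g',1)=E\int\chi_kY_k$. Connect $X_u$ to $z$ by steps of length $r_k$, and do the same for the constant curve $z$. This gives
$$|Y(g',1)-Y(z,1)|\le C_{N_0}R'^{N_1}q_0^*(z),$$
with $N_1$ independent of $N_0$. Fix $N_0=N_1+1$. For large $R$, curves with $|g'-z|_1>R$ then contribute at most $\varepsilon q_0^*(z)$ to $q_0(z)$.

By (5.1), (5.2) and (5.5), the standard deviation of $\int\chi\,a(X)$ from $g'$ is at most $CR'^Nq_0^*(z)$. By Girsanov's formula, the same bound holds for derivatives of its mean along bounded inputs. Lemma 3.1 on $[0,\frac14]$ then shows that $Y(\cdot,1)$ has Lipschitz constant $C_Rq_0^*(z)$ in the $L^1$ norm of inputs near $0$.

Now let $|g'-z|_1\le R$, and split the input of $g'-g$ at a small time $d$. The early part changes $Y$ by at most $C_Rd^{1-\alpha}q_0^*(z)$. Adding the late part to $g$ changes $Y$ by at most $C_{R,d}\,S(g,1)$, by Girsanov's theorem. This proves (5.4).

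*Step 2. Transfer between Lebesgue measure and the process.* Consider families $v_j\ge0$, $j\ge0$, with $v_j(z')\le Cv_j(z)$ for $|z-z'|\le r_j$. Put
$$\|v\|=\sup_{k,z}\,r_k^{-1}\int_z^{z+r_k}\sum_{j\ge k}v_j.$$
When $\|v\|<\infty$, the John–Nirenberg stopping argument gives two facts.

- (i) $\int_z^{z+1}\exp\big(c\sum_jv_j/\|v\|\big)\le C$.
- (ii) If $\sum_{j\ge k}v_j\le A_0$ on a fixed proportion of every interval of length $r_k$, for every $k$, then $\|v\|\le CA_0$.

By (i), Lemma 4.1 and the entropy inequality,
$$\sum_j\int_{1/4}^{200}Ev_j(X_t)\,dt\le C\|v\|.\tag{5.6}$$

Let $\bar m_i(t)$ be the supremum of $m(u,2^{-i})$ over $u\ge0$ with $|u-t|\le200\cdot2^{-i}$. We claim that for $R\ge CA$,
$$\sum_i\int_{1/4}^{200}E\big[\bar m_i^N1_{\{\bar m_i>R\}}\,v_{i+k}(X_t)\big]\,dt\le C2^ke^{-cR^2}\|v\|.\tag{5.7}$$
For $0\le n\le i$, let $\xi_n$ be the modulus at scale $2^{n-i}$ on $\{u\ge0:|u-t|\le400\cdot2^{n-i}\}$. Then $\bar m_i\le CA+C\max_n2^{-n/6}\xi_n$.

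Condition at the left end $t'$ of that interval. We always have $|X_t-g_{t'}(t)|\le C\xi_nr_{i-n}$, and $\xi_n\le C$ with conditional probability at least $\frac12$. Therefore
$$E\big[1_{\{x\le\xi_n<2x\}}v_{i+k}(X_t)\big]\le Ce^{-cx^2}Ev_{i+k}^{(D)}(X_t),\qquad D=Cx\,2^{(k+n)H},$$
where $v_j^{(D)}(z)$ is the supremum of $v_j$ within distance $Dr_j$ of $z$. Since $\|v^{(D)}\|\le CD^2\|v\|$, (5.6) gives (5.7).

*Step 3. $\|q^2\|\le C$.* The norm is finite, because $q_j\le C(\sigma)r_j$ for regular $\sigma$. Also $\|q^{*2}\|\le C\|q^2\|$, since $H<\frac34$.

Start a solution from any constant curve, and work at scale $2^{-k}$. By (5.3), (5.4), (5.6) and (5.7), the mean of $\sum_{j\ge k}q_j(X_t)^2$ over $t\in[2^{-k},2^{1-k}]$ is at most
$$A_0=C_{R,\varepsilon}+C(\varepsilon^2+e^{-cR^2})\|q^2\|.$$
In particular, each $q_j^2\le CA_0$.

Given an interval of length $r_k$, start at its centre and at a smaller comparable scale. With probability at least $\frac12$, $X_t$ lies in the part of the interval where $\sum_{j\ge k}q_j^2\le CA_0$. By (4.1), that part is a fixed proportion of the interval. So (ii) gives $\|q^2\|\le CA_0$. Take $\varepsilon$ small and $R$ large, and absorb.

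*Step 4. Conclusion.* Consider $\beta$ at time $0$ and scale $1$. Take $\bar a=Y(X_0,1)$ and $e_k=|Y_k-\bar a|$. The difference $\int_u^t(Y_{k+1}-Y_k)$ equals $\int_u^t\Delta_k$, up to two integrals of $e_{k+1}$ over intervals of length $2^{-k}$. Also $Y_k\to a(X)$. So (5.1) gives, for $t-u\asymp2^{-n}$,
$$\Big\|\frac1{t-u}\int_u^t(a(X)-\bar a)\Big\|_{L^2}^2\le C\sum_{k\ge n}2^{-(k-n)/2}\,2^n\int_{[0,12]\cap\{|r-t|\le C2^{-n}\}}Ee_k(r)^2\,dr.$$
Multiply by $2^{-2\theta n}$, sum over $n$, and average over $t\in[9,10]$. This gives $\beta^2\le C\sum_k2^{-2\theta k}\int_0^{12}Ee_k^2$.

By (2.3), $e_k(r)\le C((1+k)\Xi)^N\sum_{i\le k}q_i(X_r)$. We may therefore take
$$\mathbf B(s,2^{-i})=C\,\Xi(s,2^{-i})^N\sum_k2^{-\theta k}\,2^i\int_s^{s+50\cdot2^{-i}}q_{i+k}(X_r)^2\,dr.$$
For each $k$ use (5.7) with $R=C(A+k)$, and use (5.6) on the complementary event. Step 3 completes the proof. ∎

## 6. Time changes

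Let $\sigma$ be regular, and consider the solution from $x_0$. Fix $s$ and $\ell\le\ell_*$, and rescale them to $0$ and $1$. Write $g=g_s$, and let $m,\beta,G,G^*$ be taken at $(s,g,\ell)$.

Let $\tau$ be smooth, with $\tau(0)=0$, with $\tau'$ supported in $[\frac12,7]$, and with derivatives bounded by fixed constants. In the original units put
$$\gamma[\tau]=E_s\int\tau'(x)\,\gamma_{s+\ell x}\,dx.$$
Let $\vartheta={\rm id}+\varepsilon\tau$. Let $\Phi(\varepsilon)$ be the value when $\sigma$ is replaced by $\vartheta'(t)^H\sigma$. Then $\Phi'(0)=H\gamma[\tau]$.

Compose that solution with $\upsilon=\vartheta^{-1}$. Since $\sigma$ does not depend on time, the result solves the equation with coefficient $\sigma$, curve $g\circ\upsilon$, and kernel $K(r-u)+\kappa^\varepsilon(r,u)$, where
$$\kappa^\varepsilon(r,u)=K(r-u)\Big(\Big[\frac{\upsilon(r)-\upsilon(u)}{(r-u)\,\upsilon'(u)}\Big]^{\alpha-1}-1\Big).$$

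The horizon $T$ and the weight $\mu$ are displaced by $O(\varepsilon\ell)$ in the original units. Restoring them in the stochastic part of $F$ costs $O(\varepsilon\ell)$, since $\Psi'$ and $\Psi''$ are bounded. The contribution of $g$ to $\int\mu g_T$ has not changed. So let $h^\varepsilon$ be $g\circ\upsilon-g$, cut off smoothly between the original times $T+\frac12$ and $T+1$. Then
$$\Phi(\varepsilon)=\hat\Phi(\varepsilon)+O(\varepsilon),\tag{6.1}$$
where $\hat\Phi(\varepsilon)$ is the value of the original equation with the additional adapted input
$$\psi^\varepsilon=I^{-1}h^\varepsilon+\int k^\varepsilon(\cdot,u)\,dM_u,\qquad k^\varepsilon(\cdot,u)=I^{-1}\kappa^\varepsilon(\cdot,u).$$
If $\tau$ has compact support before $T$, there is no error in (6.1).

The kernel $\kappa^\varepsilon$ vanishes for $u\ge8$. It is $(r-u)^\alpha$ times a smooth function, and for large $r$ it is a combination of two translates of $K$. Together with (2.4), this gives, for $n=1,2$,
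$$|\partial_\varepsilon^nk^\varepsilon(r,u)|\le C(1+r)^{-1-\alpha},\qquad|\partial_\varepsilon^nI^{-1}h^\varepsilon(r)|\le Cm(1+r)^{-4/3}.$$
By Girsanov's theorem, $\hat\Phi'(0)=\mathcal D(\partial_\varepsilon\psi^\varepsilon|_{\varepsilon=0})$.

Nothing so far uses $s\le T-\delta$. For $\tau'\ge0$, the bound $|\mathcal D(\psi)|\le CE\|\psi\|_1$ gives $\ell\gamma[\tau]\le Cm\sqrt\ell$. Apply this with $s=0$ on dyadic intervals, and with $s=T-3\ell$. We obtain
$$E\int_{[0,d]\cup[T-d,T]}\gamma_t\,dt\le C\sqrt d\tag{6.2}$$
for small $d$, with $C$ independent of $\delta$.

Now assume again that $s\le T-\delta$. For $\tau'=\chi$ put $\gamma(s,\ell)=1+\gamma[\tau]$.

**Proposition 6.1.** *(a) $\gamma(s,\ell)\le CmG^*$.*

*(b) If $\beta\le c\,(mG^*/G)^{-N}$, for suitable $c$ and $N$, then $\gamma(s,\ell)\asymp G$.*

**Proof.** We first show that, for $0\le\varepsilon\le c/m$,
$$|\Phi(\varepsilon)-\Phi(0)-\varepsilon H\gamma[\tau]|\le C\varepsilon+C\varepsilon^2m^2G^*.\tag{6.3}$$
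Solving a linear Volterra equation expresses $\psi^\varepsilon$ as an affine functional of $M+\int\psi^\varepsilon$, with the same bounds on its coefficients. Girsanov's theorem on $[0,10]$ then gives
$$\hat\Phi(\varepsilon)=E\big[\mathcal E_\varepsilon\,f(10,g_{10}+I\zeta^\varepsilon)\big].$$
Here $\zeta^\varepsilon$ is the part of that functional after time 10, and $\|\partial_\varepsilon^n\mathcal E_\varepsilon\|_{L^2}\le Cm^n$ for $n\le2$.

Split $f(10,\cdot)$ into its affine part at $g$ and the remainder $\rho$. By Proposition 3.2 and both parts of Corollary 3.3, the $n$th derivative of $\rho$ in $\varepsilon$ is at most $C\xi^Nm^nG^*$.

The affine part contributes $f(10,g)+Df(10,g)h^\varepsilon$. By (2.4), $\partial_\varepsilon^2h^\varepsilon$ is a sum over dyadic $L\ge1$ of pieces that vanish after $10+4L$ and have input norm at most $CmL^{-11/6}$ at scale $L$. By (3.3), these contribute at most $Cm\sum_LL^{-5/6}G(L)\le CmG^*$. Together with (6.1), this proves (6.3).

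By (3.1) and (3.2), $|\Phi(\varepsilon)-\Phi(0)|\le CG$. Taking $\varepsilon=c/m$ in (6.3) proves (a).

For (b), let $X^\varepsilon$ be the solution with coefficient $\vartheta'^H\sigma$. The time change, the $L^2$ bound on $\mathcal E_\varepsilon$ and an integration by parts give
$$\Big\|\int_0^u(a(X^\varepsilon)-\bar a)\Big\|_{L^2}\le C\sqrt\beta,\qquad u\le8.$$
So (3.9) holds at $t=8$ with $C\beta^{\theta/2}$. Lemma 3.5 with $j=\vartheta'^H$, and Lemma 3.4(b), give
$$c\,\varepsilon(G_8-1)-C\beta^{\theta/2}G\le\Phi(\varepsilon)-\Phi(0)\le C\varepsilon G+C\beta^{\theta/2}G.$$
Take $\varepsilon=c'G/(m^2G^*)$ with $c'$ small. Under the hypothesis on $\beta$, (6.3) yields $cG-C\le\gamma[\tau]\le CG$. Since $\gamma[\tau]\ge0$, this proves (b). ∎

**Proposition 6.2.** *If $\int\tau'=0$, then*
$$|\gamma[\tau]|\le CmG^*\Big(\beta+\sum_{n\ge0}2^{-n/4}\big(E_s\,\beta(s+7\ell,g_{s+7\ell},2^n\ell)^2\big)^{1/2}\Big).$$

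**Proof.** Now $\Phi=\hat\Phi$, so
$$H\gamma[\tau]=-Df(0,g)(\tau g')+\mathcal D\Big(I^{-1}\int_0^7\dot\kappa(\cdot,u)\,dM_u\Big),$$
where
$$\dot\kappa(r,u)=(1-\alpha)K(r-u)\Big(\frac{\tau(r)-\tau(u)}{r-u}-\tau'(u)\Big).$$
The first term is $O(m\beta G^*)$, by (2.4) and (3.11). Put
$$J(\kappa)=E\Big[Df(t,\tilde g)\int_0^7\kappa(\cdot,u)\,d\tilde M_u\Big].$$
By Corollary 3.6(a) and Lemma 3.5, the second term is $J(\dot\kappa)+O(\beta G^*)$. In replacing $dM$ by $d\tilde M$ we use that the affine part of $f$ contributes mean zero in both cases.

The Cameron–Martin formula gives
$$E\Big[Df(t,\tilde g)I\chi\int\tau'\,d\tilde M\Big]=E\Big[Df(t,\tilde g)I\tau'\int\chi\,d\tilde M\Big],$$
since both sides are the same mixed second derivative. Hence $J(\dot\kappa)=J(\kappa_1)$, where
$$\kappa_1(r,u)=\dot\kappa(r,u)+(1-\alpha)\big(I\chi(r)\,\tau'(u)-I\tau'(r)\,\chi(u)\big).$$
Because $\int\chi=1$ and $\int\tau'=0$, the terms of order $r^{\alpha-1}$ cancel. So $|\kappa_1|+r|\partial_r\kappa_1|\le Cr^{\alpha-2}$ for $r\ge8$.

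Let $h$ be $\int_0^7\kappa_1(\cdot,u)\,dM_u$, multiplied by a smooth cutoff that is $0$ before time 8 and $1$ after time 9. Reversing the two approximations gives
$$J(\kappa_1)=E\,Df(7,g_7)h+O(\beta G^*).$$
Split $h$ into smooth pieces supported in $[7+L/2,7+4L]$, with $L=2^n$. By (3.11) at scale $L$ and by (3.2), the $n$th piece contributes at most
$$CG^*L^{\theta-1/2}\,E\big[\xi^N\beta(7,g_7,L)\big].$$
Cauchy–Schwarz finishes the proof. ∎

## 7. Uniqueness

Let $\sigma$ be regular. We zoom in on a random time. Take $s_0\le T-2\delta$ and $\ell_0\le\ell_*$. With the $U_j$ independent of the solution, put
$$\ell_j=2^{-j}\ell_0,\qquad s_{j+1}=s_j+\ell_{j+1}U_{j+1}.$$
Let $\mathcal G_j$ be generated by $U_1,\dots,U_j$ and the past at time $s_j$. Let $\gamma_j,G_j,G_j^*,m_j,\beta_j$ be the quantities of Section 6 at $(s_j,\ell_j)$, and let $R_j=G_j^*/G_j$. Then $\gamma_j$ is a $\mathcal G_j$-martingale, with limit $\gamma_\infty=1+\gamma_{s_\infty}$.

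This chain can be restarted at any step. *Tight* will mean tight uniformly in regular $\sigma$ and in all starting data with $m_0,R_0\le A$.

**Lemma 7.1.** *Let $v_j=E[(\gamma_{j+1}/\gamma_j-1)^2\mid\mathcal G_j]$. Then $\sup_jR_j$, $G_0/\gamma_\infty$ and $\sum_jm_jv_j$ are tight. In particular, $\gamma_0\ge c(A)G_0$.*

**Proof.** Put $\Xi_i=\Xi(s_i,\ell_i)$. Put $\mathbf B_i=\mathbf B(s_i,\ell_i)$ for $i\ge1$, and $\mathbf B_0=C$. The law of $s_i$ has a bounded density at scale $\ell_0$. So Proposition 5.1 gives $\sum_iE[\Xi_i^N\mathbf B_i]\le C(A,N)$.

*Step 1.* Choose $n$ with $2^{-\theta n}\le c_2$. Let $\mathcal N$ be the number of $i$ such that $\beta(t,g_t,\ell_i)>\beta_0(n)$ for some $t\in[s_i,s_i+2\ell_i]$. By Doob's inequality, $E\mathcal N\le C(A)$. Apply Corollary 3.6(b) repeatedly at the state $(s_j,g_{s_j})$, and use (3.2) at the exceptional scales. This gives $R_j\le C^{1+\mathcal N}\Xi_0^NA$ for all $j$.

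*Step 2.* We show that, for every $N$,
$$\sum_jE\big[\Xi_j^N(\gamma_{j+1}-\gamma_j)^2/G_j^{*2}\big]\le C(A,N).\tag{7.1}$$
Let
$$e_j=E\Big[\Xi_j^{N'}\sum_{i\le j}2^{-(j-i)/4}\mathbf B_i\Big],$$
with $N'$ large. By (2.3), $\Xi_j\le C(1+j-i)\Xi_i$, so $\sum_je_j\le C(A,N')$.

With the $U$'s fixed, put
$$V_j(t)=E_t\int\chi(x)\,\gamma_{s_j+(x+2)\ell_j}\,dx,\qquad W_i=V_{i+1}-V_i.$$
By Proposition 6.2 and (2.3),
$$E\big[\Xi_j^N(\gamma_j-1-V_j(s_j))^2/G_j^{*2}\big]\le Ce_j.$$

Each $W_i$ is a martingale on $[s_{i+1},s_{i+1}+\ell_i]$, and this interval contains all later $s_j$. Apply Proposition 6.2 at its right end. On the whole interval we get
$$E\big[\Xi_i^NW_i(t)^2/G_i^{*2}\big]\le Ce_i.$$
Given $U_1,\dots,U_{i+1}$, a fixed time lies in $[s_j,s_{j+1}]$ with probability at most $C2^{i-j}$. By orthogonality of martingale increments,
$$E\big[(W_i(s_{j+1})-W_i(s_j))^2/G_i^{*2}\big]\le C2^{i-j}e_i.$$
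By Cauchy–Schwarz, the same quantity with the weight $\Xi_i^N$ is at most $C2^{(i-j)/2}e_i$.

By Proposition 6.1(a), $V_0$ satisfies these bounds with $i=0$ and a constant in place of $e_i$. Finally,
$$V_{j+1}(s_{j+1})-V_j(s_j)=W_j(s_{j+1})+\Big[V_0+\sum_{i<j}W_i\Big]_{s_j}^{s_{j+1}}.$$
By (3.2), $G_j^*\ge c\,\Xi_i^{-N}2^{-\theta(j-i)}G_i^*$. Since $2\theta<\frac12$, summing proves (7.1).

*Step 3.* Call $j\ge1$ *good* if the hypothesis of Proposition 6.1(b) holds there, and *bad* otherwise. The sum $\sum_j\Xi_{j-1}^N\beta_j^2$ has bounded mean for every $N$. With Step 1, this shows that $\sum_{j\ \rm bad}\Xi_{j-1}$ is tight. So the number of bad steps is tight. By (3.2), so is the total change of $\log G$ over the first step and the steps adjacent to bad ones.

Let $x_j=(\gamma_{j+1}/\gamma_j-1)1_{\{j\ \rm good\}}$. These are martingale differences, and $|x_j|\le CR_j|\gamma_{j+1}-\gamma_j|/G_j^*$. Stop when $R_j$ becomes large and use (7.1). It follows that $\sum_j\Xi_jx_j^2$ and $\sup_n|\sum_{j\le n}x_j|$ are tight.

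If $j$ and $j+1$ are both good, then $1+x_j\ge c\,\Xi_j^{-N}$. Hence $|\log(1+x_j)-x_j|\le C\Xi_jx_j^2$. So $\log\gamma$, and with it $\log G$, has tight oscillation along runs of good steps.

Therefore $\sup_j|\log(G_j/G_0)|$ is tight. All large $j$ are good, so $G_0/\gamma_\infty$ is tight. Thus $\gamma_0=E\gamma_\infty\ge c(A)G_0$.

Apply this last bound at the bad steps, where $m_j$ and $R_j$ are tight. It follows that $\sup_jG_j^*/\gamma_j$ is tight. Now (7.1) gives the tightness of $\sum_jm_jv_j$. ∎

**Proposition 7.2.** *As $\sigma$ ranges over the regular coefficients with a given $\Lambda$, the processes $\gamma$ are uniformly integrable on $[0,T]\times\Omega$.*

**Proof.** Let $Q=(\gamma_\infty/\gamma_0)P$.

*Return.* We claim that there is $A_1$ such that, for every $A$, the first $j\ge1$ with $m_j,R_j\le A_1$ is tight under $Q$, and so is $\gamma_j/\gamma_0$ at that step.

Let $\xi_i$ be the modulus on $[s_i,s_{i+1}]$ at scale $\ell_i$. Put $\xi_{ij}=\max(1,\xi_i,\dots,\xi_{j-1})$. Then $G_{i+1}\le C\xi_i^NG_i$, and
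$$m_j\le C2^{-j/6}A+C\max_{i<j}2^{-(j-i)/6}\xi_i,\qquad G_j^*\le C\max_{i\le j}2^{-\theta(j-i)}\xi_{ij}^NG_i+C2^{-\theta j}\xi_{0j}^NAG_0.\tag{7.2}$$
Hence $\gamma_n/\gamma_0\le C(A)\,C^n\prod_{i<n}\xi_i^N$. This ratio is therefore $Q$-tight for each fixed $n$. Moreover, with $Q$-probability tending to one uniformly as $n\to\infty$,
$$\sum_{i<n}\xi_i^2\le C_1n,\qquad\gamma_n\ge\gamma_0/n,$$
where $C_1$ does not depend on $A$.

On this event we count record times, as in Pliss's lemma. Let $y_i=\log_2(G_i/G_0)+\theta i/2$. By Proposition 6.1(a), Lemma 7.1 and (7.2), $\max_{i\le n}y_i\ge\theta n/4$ for large $n$. Since $y_{i+1}-y_i\le C\xi_i$, Cauchy–Schwarz shows that $y$ has at least $cn$ record times.

At most $C_1n/C_2$ values of $j$ satisfy $\xi_i^2>C_2(j-i)$ for some $i<j$. For large $C_2$, some record time $j\ge cn/2$ is not among them. At that time $G_i\le2^{\theta(j-i)/2}G_j$ for all $i\le j$. For large $n$, (7.2) then gives $m_j,R_j\le A_1$. This proves the claim.

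*Escape.* Now suppose $m_0,R_0\le A_1$. Let $Z$ be independent and uniform on $[Z_0,2Z_0]$. Let $\varsigma$ be the first $j$ with $v_0+\dots+v_j>Z$.

By Lemma 7.1, we can fix $Z_0$ so that $P(\varsigma=\infty)\ge\frac34$. Since $\gamma_0\le CG_0$ and $G_0/\gamma_\infty$ is tight, it follows that
$$Q(\varsigma=\infty)\ge c_3>0.$$

The variable $v_j$ is $\mathcal G_j$-measurable, so $E\gamma_\varsigma^2\le e^{2Z_0}\gamma_0^2$. Also
$$P(\varsigma<\infty,\ m_\varsigma>x)\le E\min\Big(1,\ \frac1{xZ_0}\sum_jm_jv_j\Big).$$
Thus $\gamma_\varsigma/\gamma_0$, and on $\{\varsigma<\infty\}$ also $m_\varsigma$ and $R_\varsigma$, are tight under $P$. By the second moment bound they are tight under $Q$.

*Renewal.* Let $\varsigma'$ be the next return after $\varsigma$, with $\varsigma'=\infty$ if $\varsigma=\infty$. Then $\gamma_{\varsigma'}/\gamma_0$ is $Q$-tight. Let $\varphi(x)$ be the supremum of $Q(\gamma_\infty>x\gamma_0)$ over all regular $\sigma$ and all starting data with $m_0,R_0\le A_1$. Restarting at $\varsigma'$ gives
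$$\varphi(x)\le o(1)+(1-c_3)\,\varphi(\sqrt x)\qquad(x\to\infty).$$
Hence $\varphi(x)\to0$. By the return claim, the same holds with any $A$ in place of $A_1$.

Finally take $\ell_0=\ell_*$. Then $R_0\le C$, $\gamma_0\le Cm_0$, and $m_0$ has Gaussian tails. So $\gamma_\infty$ is uniformly integrable. Varying $s_0$ covers any given compact subinterval of $(0,T)$, once $\delta$ is small. The two ends are controlled by (6.2). ∎

It remains to compare an arbitrary weak solution with regular ones. Let $a$ be Borel with values in $[\Lambda^{-1},\Lambda]$, and let $0<\varepsilon<1/(4\Lambda)$.

**Lemma 7.3.** *There are regular variances $a_r^\pm$, with values in $[1/(2\Lambda),2\Lambda]$, such that $a_r^\pm\to a\pm\varepsilon$ a.e. as $r\to0$. For small $r$, their value functions satisfy*
$$f_r^-(0,x_0)-\varepsilon\le EF\le f_r^+(0,x_0)+\varepsilon$$
*for every weak solution with variance $a$.*

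**Proof.** We prove the upper bound; the lower bound is symmetric. Let $d>0$ be small. On each interval $[nr,(n+1)r]$, let $a_n$ be the least number that $a$ exceeds on a set of measure at most $d^2r$. Choose a smooth $a_r^+$ with derivative at most $C/r$ such that, on that interval,
$$a_n+\varepsilon\le a_r^+\le\varepsilon+\max(a_{n-1},a_n,a_{n+1}).$$
Then $a_r^+\to a+\varepsilon$ at every Lebesgue point of $a$. Write $f=f_r^+$.

Divide $[0,T-\delta]$ into windows of length $\ell\asymp(dr)^{1/H}$. Condition at the start of one window, rescale it to $[0,1]$, and let $g$ be the current curve of the given solution. Put $v(u)=a_r^+(g(u))$.

For both the given solution and the regular solution from $g$, we have $|a_r^+(X_u)-v(u)|\le Cd\,\xi$. In the rescaled units, the set $A=\{a>a_r^+-\varepsilon\}$ satisfies $1_A*k_1\le Cd$. By (4.1),
$$\tilde\sigma_u=\min\big(\sigma(X_u),\sqrt{v(u)-\varepsilon}\big)$$
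differs from $\sigma(X_u)$ by $o(1)$ in measure. Here and below, $o(1)$ is uniform as $d\to0$.

By (2.2), the Itô isometry and (3.1),
$$Ef(1,g_1)=Ef\Big(1,g+I\int o_u\tilde\sigma_u\,dB_u\Big)+o(1)G_1,\qquad f(0,g)=\tilde f_v(0)+o(1)G_1,$$
where $G_1=G(1,g,1)$.

The expectation involving $\tilde\sigma$ is at most $\tilde f_{v-\varepsilon}(0)$. This is Hajek's comparison argument [Hj]. Approximate $u\mapsto o_u$ by a step function, so that $f$ is convex in each martingale increment. Then replace the increments one at a time, starting from the last, by Gaussian ones of larger variance.

Lemma 3.4(b) now gives
$$Ef(1,g_1)-f(0,g)\le o(1)G_1-c\,\varepsilon\,(G_1-1)\le o(1)$$
for small $d$. In the original units this is $o(1)\ell$ per window. Summing, $Ef(T-\delta,g_{T-\delta})\le f(0,x_0)+o(1)$.

The interval $[T-\delta,T]$ contributes at most $C\sqrt\delta$, with $C$ independent of $\delta$, because $\Psi$ is Lipschitz. Choose first $\delta$ and then $d$ small. ∎

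**Theorem 7.4.** *Let $0<H<\frac12$ and $x_0\in\mathbb R$. Let $b(t,x)$ be bounded and Borel, and let $\sigma(x)$ be Borel with $0<\inf|\sigma|\le\sup|\sigma|<\infty$. Then (1.1) has a continuous weak solution, and the joint law of $(X,B)$ is unique.*

*For $b=0$, the law of $X$ depends continuously on $\sigma^2$ under local convergence in measure with uniform ellipticity bounds.*

**Proof.** First let $b=0$. Replacing $B$ by $\int{\rm sgn}\,\sigma(X)\,dB$, we may assume $\sigma>0$. Existence is Theorem 4.2.

For uniqueness, put $a^\lambda=a_r^-+\lambda(a_r^+-a_r^-)$ for $\lambda\in[0,1]$. By Lemma 2.1(c),
$$f_r^+(0,x_0)-f_r^-(0,x_0)=\int_0^1E\int_0^T\frac{a_r^+-a_r^-}{2a^\lambda}(X_t^\lambda)\,\gamma_t^\lambda\,dt\,d\lambda.$$
As $r\to0$, (4.1) shows that $(a_r^+-a_r^-)(X^\lambda)\to2\varepsilon$ in measure, uniformly in $\lambda$. By Proposition 7.2, the upper limit of the right side is at most $C\varepsilon$, with $C$ independent of $\varepsilon$. Lemma 7.3 now shows that $EF$ is the same for all weak solutions.

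Varying $\Psi$ determines the law of $\int\mu g_T$ for every $\mu\ge0$. These variables have Gaussian tails. Their joint moment generating functions are therefore entire, and they are known on the positive orthant. So the joint laws are determined.

The functions $u\mapsto\int\mu(r)K(r-u)\,dr$ span a dense subspace of $L^2(0,T)$. Indeed, suppose $\int_0^TK(r-u)\phi(u)\,du$ vanishes on $(T+1,T+2)$. By analyticity it vanishes for all $r>T$, and expanding at infinity shows that all moments of $\phi$ are zero.

Hence the law of $M$ is determined. So is the law of $X=x_0+K*dM$ together with $B=\int dM/\sigma(X)$.

A bounded drift is added or removed by Girsanov's theorem, with the bounded integrand $b/\sigma$. The continuity statement follows from Theorem 4.2 and uniqueness. ∎

**Example 7.5.** Let $A$ be a Borel set such that both $A$ and its complement meet every interval in positive measure. The coefficient $\sigma=1+L1_A$ has no version that is continuous at any point or monotone on any interval. Theorem 7.4 applies for every $L>0$. All mollifications of $\sigma$ lead to the same limiting law.

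**Remark 7.6.** The proof needs a scalar equation in Lemma 2.1, and a time-independent $\sigma$ in Sections 5 and 6. It does not settle the corresponding question for the stochastic heat equation with a Borel coefficient. There one would need time changes that vary in space, and these are not Girsanov transformations.
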